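\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\BM}{\mathcal{B}}
\newcommand{\ES}{\mathcal{E}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\conv}{\operatorname{conv}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Spaces with enough symmetries]{Banach--Mazur distances between spaces with enough symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finite dimensional normed space has enough symmetries if only the scalar operators commute with all its isometries. We show that for every $n\geq 2$ there are two $n$-dimensional spaces with enough symmetries whose Banach--Mazur distance is at least $cn/\log n$. The diameter of this class is therefore $n^{1-o(1)}$, whereas for spaces with a symmetric basis it is of order $\sqrt n$. Up to the logarithmic factor, this answers a problem stated by Lassak and Szarek. We also show that for $1\leq t\leq cn/\log n$, the class contains $\exp\exp(cn/t)$ spaces at mutual distances greater than $t$. For $t\geq 50$, the exponent $n/t$ is optimal up to a factor $\log t$, even among all $n$-dimensional spaces.
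\end{abstract}

\maketitle

\section{Introduction.}

A recurring theme in the local theory of Banach spaces is that symmetric spaces are much closer to one another than arbitrary ones, see \cite{TJ2, LaS}. The weakest of the usual symmetry assumptions is that of having enough symmetries, which goes back to Garling and Gordon \cite{GG}. The purpose of this paper is to show that this assumption has almost no effect on the largest possible distances.

Unless otherwise stated, normed spaces are real and $n\geq 2$. The Banach--Mazur distance between two $n$-dimensional spaces $X$ and $Y$ is
$$
d(X,Y)=\inf\bigl\{\norm{T}\norm{T^{-1}}\, :\, T\colon X\to Y\ \hbox{is an isomorphism}\bigr\}.
$$
We let $\BM_n$ be the set of isometry classes of $n$-dimensional spaces. A space $X$ has \emph{enough symmetries} if every operator which commutes with all linear isometries of $X$ is a multiple of the identity. We let $\ES_n\subset\BM_n$ be the corresponding subset. It contains the spaces with a $1$-symmetric basis, the spaces of matrices with a unitarily invariant norm, and their injective and projective tensor products, whenever these have dimension $n$.

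By John's theorem \cite{J} we have $\diam(\BM_n)\leq n$, and Gluskin \cite{G} proved that $\diam(\BM_n)\geq cn$. For spaces with a $1$-symmetric basis, Tomczak-Jaegermann \cite{TJ1} showed that the diameter is only of order $\sqrt n$. For spaces with a $1$-unconditional basis, Lindenstrauss and Szankowski \cite{LiS} obtained the upper bound $n^{2/3+o(1)}$. In their recent survey, Lassak and Szarek ask for the order of magnitude of $\diam(\ES_n)$, see \cite[Problem 34]{LaS}. The pair $(\ell^1_n,\ell^2_n)$ shows that it is at least $\sqrt n$, and we are not aware of an earlier lower bound of larger order. Gluskin's theorem does not provide one. Indeed, by a result of Mankiewicz \cite{M}, random spaces of that type can be at distance of order $\sqrt n$ from the whole class $\ES_n$.

We will prove that
\begin{equation}\label{1Main}
c\,\frac{n}{\log n}\,\leq\,\diam(\ES_n)\,\leq\, n,\qquad n\geq 2,
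\end{equation}
and that the same holds for complex spaces. Thus no bound $Cn^{\alpha}$ with $\alpha<1$ is valid on $\ES_n$. This determines the power of $n$ in the above problem, but it does not give the exact order: we do not know whether the logarithm in (\ref{1Main}) can be removed. We do obtain the exact order once the distance to Hilbert space is prescribed. If $1\leq D\leq c\sqrt{n/\log n}$, then
$$
cD^2\,\leq\,\diam\bigl\{X\in\ES_n\, :\, d(X,\ell^2_n)\leq D\bigr\}\,\leq\, D^2 .
$$

Distant spaces with enough symmetries are also very numerous. For $1\leq t\leq cn/\log n$, we find $\exp\exp(cn/t)$ of them at mutual distances greater than $t$. For fixed $t$ and without any symmetry requirement, a doubly exponential estimate of this kind is due to Pisier \cite{P2}.

The proof is based on Gluskin's method, which combines random convex hulls, a volume estimate and a net of operators. We refer to \cite{MT} for this method and its many variants. The additional observation is that in every dimension there is a compact group of orthogonal matrices with trivial commutant and with only polynomially many elements at scale $n^{-1/2}$. A random body can be made invariant under such a group at the cost of a factor $\sqrt{\log n}$ in its Gaussian mean width. Section 2 contains this estimate, and the groups are described in Section 3. Section 4 is devoted to a lower bound valid for any compact group, from which (\ref{1Main}) follows. In Section 5 we count distant spaces. The upper estimate given there rests on an approximation argument of Barvinok \cite{B}. Section 6 treats the complex case and some particular groups.

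\bigskip
Let us fix some notation. The Euclidean norm of $\R^n$ is denoted by $\vert\cdot\vert$ and its closed unit ball by $B$. For a matrix $T$, the symbol $\norm{T}$ stands for the operator norm on $\ell^2_n$, unless other spaces are indicated. By a body we mean a compact convex set $K=-K$ with nonempty interior. We write
$$
h_K(y)=\sup_{u\in K}\langle u,y\rangle
\qquad\hbox{and}\qquad
v(K)=\Bigl(\frac{\vol(K)}{\vol(B)}\Bigr)^{1/n}
$$
for its support function and its volume radius. A $\delta$-net of a set $A$ is a subset $F\subset A$ such that every point of $A$ is at distance at most $\delta$ from a point of $F$. Logarithms are natural, and $c,C$ denote positive absolute constants. No attempt is made to optimize numerical values. Background on convex bodies and on distances can be found in \cite{P1} and \cite{TJ2}.

\medskip
\section{Preliminaries on convex hulls of orbits.}

Let $\gamma$ be a standard Gaussian vector in $\R^n$ and let $\sigma$ be the rotation invariant probability measure on the unit sphere $S^{n-1}$. We will use three classical facts, for which we refer to \cite{P1}. The last one is Urysohn's inequality.

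\begin{lemma}\label{2Classical}\
\begin{itemize}
\item[(1)] In a real normed space of dimension $s$, any subset of a ball of radius $R$ has a $\delta$-net with at most $(1+2R/\delta)^s$ elements.
\item[(2)] For any $u_1,\ldots,u_N\in B$, we have $\E\max_j\vert\langle u_j,\gamma\rangle\vert\leq\sqrt{2\log(2N)}$.
\item[(3)] For any body $K\subset\R^n$, we have $v(K)\leq\int_{S^{n-1}}h_K\,d\sigma$.
\end{itemize}
\end{lemma}

The vector $\gamma/\vert\gamma\vert$ has law $\sigma$ and is independent of $\vert\gamma\vert$. Moreover
$$
\E\vert\gamma\vert\,\geq\, n^{-1/2}\,\E\sum_{i=1}^n\vert\gamma_i\vert\,=\,\sqrt{2n/\pi}.
$$
Hence part (2) implies that
\begin{equation}\label{2Sphere}
\int_{S^{n-1}}\max_{j\leq N}\vert\langle u_j,y\rangle\vert\,d\sigma(y)\,\leq\,\Bigl(\frac{\pi\log(2N)}{n}\Bigr)^{1/2},\qquad u_1,\ldots,u_N\in B.
\end{equation}

The size of a group will be measured as follows.

\begin{definition}\label{2Nu}
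For a compact subgroup $G\subset O(n)$, we let $\nu(G)$ be the least cardinality of an $n^{-1/2}$-net of $G$ for the operator norm.
\end{definition}

Of course $\nu(G)\leq\vert G\vert$ if $G$ is finite. Now fix a compact subgroup $G\subset O(n)$, an integer $m\geq 1$ and a real number $D\geq 1$. To any $x=(x_1,\ldots,x_m)\in B^m$ we associate the body
\begin{equation}\label{2K}
K(x)=\conv\Bigl(\bigl\{\pm gx_i\, :\, g\in G,\ 1\leq i\leq m\bigr\}\cup D^{-1}B\Bigr).
\end{equation}
It is $G$-invariant, it contains $x_1,\ldots,x_m$, and
\begin{equation}\label{2Incl}
D^{-1}B\subset K(x)\subset B.
\end{equation}
The next lemma says that in terms of volume radius, $K(x)$ is comparable to the smaller of these two balls. Note that it holds for every $x$, and not only with high probability.

\begin{lemma}\label{2Volume}
Assume that
\begin{equation}\label{2Cond}
D^2\log\bigl(2m\,\nu(G)\bigr)\leq n.
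\end{equation}
Then $v(K(x))\leq 4/D$ for every $x\in B^m$.
\end{lemma}

\begin{proof}
Let $F$ be an $n^{-1/2}$-net of $G$ with $\nu(G)$ elements. For any $y\in S^{n-1}$, we have
$$
h_{K(x)}(y)\,\leq\,\max_{f\in F,\ i\leq m}\vert\langle fx_i,y\rangle\vert+n^{-1/2}+D^{-1}.
$$
By (\ref{2Sphere}) and (\ref{2Cond}), the first term has $\sigma$-average at most $\sqrt{\pi}/D$. Condition (\ref{2Cond}) also gives $D^2\log 2\leq n$. Applying Urysohn's inequality, we obtain
$$
v(K(x))\,\leq\,\bigl(\sqrt\pi+(\log 2)^{-1/2}+1\bigr)D^{-1}\,\leq\, 4/D.\qedhere
$$
\end{proof}

\medskip
\section{Small groups with trivial commutant.}

We say that $G\subset O(n)$ has trivial commutant if the only real matrices commuting with $G$ are the scalar ones. In this case, any $G$-invariant norm on $\R^n$ has enough symmetries. The group of signed permutation matrices has trivial commutant, but it is far too large for (\ref{2Cond}). We will use instead a tensor product of two well-known representations.

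The first one is the real Pauli group. Let
$$
U=\begin{pmatrix}0&1\\1&0\end{pmatrix}\qquad\hbox{and}\qquad V=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
$$
We have $U^2=V^2=I$ and $UV=-VU$, and the matrices $I,U,V,UV$ form a basis of $M_2(\R)$. Hence for $k\geq 1$,
$$
P_k=\bigl\{\pm A_1\otimes\cdots\otimes A_k\, :\, A_j\in\{I,U,V,UV\}\bigr\}
$$
is a subgroup of $O(2^k)$ of order $2\cdot 4^k$, which spans $M_{2^k}(\R)$. The same is true of $P_0=\{\pm1\}$.

The second one takes care of odd dimensions. For an integer $l\geq 0$, let
$$
\pi_l\colon SO(3)\longrightarrow O(2l+1)
$$
be the representation on the real spherical harmonics of degree $l$. We need two standard properties, see \cite[Chap.~II]{BD}. The complexification of $\pi_l$ is irreducible, so that $\pi_l(SO(3))$ has trivial commutant by Schur's lemma. Further, if $R(\theta)$ is the rotation of angle $\theta$ about a fixed axis, then the eigenvalues of $\pi_l(R(\theta))$ are the numbers $e^{ij\theta}$, $-l\leq j\leq l$. It follows that
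\begin{equation}\label{3Lip}
\norm{\pi_l(R(\theta))-\pi_l(R(\theta'))}=\norm{\pi_l(R(\theta-\theta'))-I}\leq l\,\vert\theta-\theta'\vert.
\end{equation}

\begin{proposition}\label{3Group}
For every $n\geq 2$, there is a compact subgroup $G_n\subset O(n)$ with trivial commutant such that $\nu(G_n)\leq n^{16}$.
\end{proposition}

\begin{proof}
Write $n=2^k(2l+1)$, identify $\R^n$ with $\R^{2^k}\otimes\R^{2l+1}$, and set
$$
G_n=\bigl\{A\otimes\pi_l(R)\, :\, A\in P_k,\ R\in SO(3)\bigr\}.
$$
A matrix commuting with $G_n$ commutes with $M_{2^k}(\R)\otimes I$, so it has the form $I\otimes S$. Then $S$ commutes with $\pi_l(SO(3))$, and hence it is scalar.

By the Euler parametrization, every $R\in SO(3)$ is a product $R_3(\theta_1)R_2(\theta_2)R_3(\theta_3)$, where $R_j(\theta)$ denotes the rotation of angle $\theta$ about the $j$th coordinate axis. Let $q=5n^2$, and let $R'$ be obtained from $R$ by replacing each of the three angles by a nearest multiple of $2\pi/q$. There are at most $q^3$ possible values of $R'$. Since $l\leq n/2$, (\ref{3Lip}) yields
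$$
\norm{A\otimes\pi_l(R)-A\otimes\pi_l(R')}\,\leq\,\frac{3\pi l}{q}\,\leq\,\frac1n,\qquad A\in P_k.
$$
Consequently $\nu(G_n)\leq 2\cdot 4^k q^3\leq 250\,n^8\leq n^{16}$.
\end{proof}

\medskip
\section{Distant norms invariant under a given group}

Here is the general result behind (\ref{1Main}). No irreducibility is assumed.

\begin{theorem}\label{4Main}
Let $G\subset O(n)$ be a compact subgroup. Let $m$ be an integer and let $D\geq 1$ be a real number such that
$$
m\geq 3n\log(4n)\qquad\hbox{and}\qquad D^2\log\bigl(2m\,\nu(G)\bigr)\leq n.
$$
Set $J=\lfloor 2^{nm/2}\rfloor$. Then there are $G$-invariant norms $\norm{\cdot}_1,\ldots,\norm{\cdot}_J$ on $\R^n$ such that
$$
\vert u\vert\leq\norm{u}_j\leq D\vert u\vert,\qquad u\in\R^n,\ 1\leq j\leq J,
$$
and such that the spaces $X_j=(\R^n,\norm{\cdot}_j)$ satisfy
$$
d(X_j,X_{j'})>\frac{D^2}{576},\qquad j\neq j'.
$$
\end{theorem}

\begin{proof}
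We use the bodies $K(x)$ defined by (\ref{2K}), and we set $\rho=D/24$. Say that a pair $(x,y)\in B^m\times B^m$ is \emph{bad} if there is a matrix $T$ such that
\begin{equation}\label{4Bad}
\vert\det T\vert=1\qquad\hbox{and}\qquad TK(x)\subset\rho K(y).
\end{equation}
Following Gluskin's scheme, we will show that bad pairs are extremely rare.

\smallskip\noindent
{\it First step: reduction to finitely many operators.} Consider the set
$$
\mathcal T=\bigl\{T\in M_n(\R)\, :\, \vert\det T\vert=1,\ \norm{T}\leq\rho D\bigr\}.
$$
By Lemma \ref{2Classical}, (1), it has a $(\rho/D)$-net $\mathcal N\subset\mathcal T$ such that
\begin{equation}\label{4Net}
\vert\mathcal N\vert\leq(1+2D^2)^{n^2}\leq(4n)^{n^2}.
\end{equation}
The last inequality holds because $D^2\leq n/\log 2$. If $\mathcal T$ is empty, then so is $\mathcal N$.

Suppose that (\ref{4Bad}) holds. By (\ref{2Incl}) we have $T(D^{-1}B)\subset\rho B$, so that $T\in\mathcal T$. Choose $S\in\mathcal N$ with $\norm{S-T}\leq\rho/D$. Using (\ref{2Incl}) again, we find that
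$$
Sx_i=Tx_i+(S-T)x_i\,\in\,\rho K(y)+\rho D^{-1}B\,\subset\,2\rho K(y)
$$
for every $i\leq m$. Therefore every bad pair belongs to the closed set
$$
\Omega=\bigcup_{S\in\mathcal N}\bigl\{(x,y)\in B^m\times B^m\, :\, Sx_i\in2\rho K(y)\ \hbox{for all}\ i\leq m\bigr\}.
$$

\smallskip\noindent
{\it Second step: the measure of $\Omega$.} Let $x_1,\ldots,x_m,y_1,\ldots,y_m$ be independent and uniformly distributed in $B$. Fix $S\in\mathcal N$ and condition on $y$. Since $S$ preserves volume, Lemma \ref{2Volume} gives
$$
\Prob\bigl(Sx_i\in2\rho K(y)\,\big\vert\, y\bigr)\,\leq\,\frac{\vol\bigl(2\rho K(y)\bigr)}{\vol(B)}\,\leq\,\Bigl(\frac{8\rho}{D}\Bigr)^n=3^{-n}.
$$
Given $y$, these $m$ events are independent. Together with (\ref{4Net}), this shows that
$$
\Prob\bigl((x,y)\in\Omega\bigr)\leq(4n)^{n^2}\,3^{-nm}.
$$
The assumption on $m$ implies that $(4n)^{n^2}\leq e^{nm/3}\leq(3/2)^{nm}$. Hence
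\begin{equation}\label{4Prob}
\Prob\bigl((x,y)\in\Omega\bigr)\leq 2^{-nm}.
\end{equation}

\smallskip\noindent
{\it Third step: choice of the norms.} Let $x^1,\ldots,x^J$ be independent and uniformly distributed in $B^m$. By (\ref{4Prob}), the probability that $(x^j,x^{j'})\in\Omega$ for some ordered pair of distinct indices is at most $J(J-1)2^{-nm}<1$. We can thus fix $x^1,\ldots,x^J$ so that none of these pairs is bad. Let $\norm{\cdot}_j$ be the norm with unit ball $K(x^j)$. It is $G$-invariant, and its comparison with the Euclidean norm is given by (\ref{2Incl}).

Let $j\neq j'$ and let $T\colon X_j\to X_{j'}$ be an isomorphism. The product of the norms of $T$ and $T^{-1}$ does not change if $T$ is multiplied by a nonzero scalar, so we may assume that $\vert\det T\vert=1$. Neither $(x^j,x^{j'})$ nor $(x^{j'},x^j)$ is bad, and hence
$$
\norm{T\colon X_j\to X_{j'}}>\rho\qquad\hbox{and}\qquad\norm{T^{-1}\colon X_{j'}\to X_j}>\rho.
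$$
The infimum defining the distance is attained, so that $d(X_j,X_{j'})>\rho^2=D^2/576$.
\end{proof}

For a compact subgroup $G\subset O(n)$, let $\Delta(G)$ be the supremum of $d(X,Y)$ over all pairs of spaces given by $G$-invariant norms on $\R^n$.

\begin{corollary}\label{4Delta}
For every $n\geq 2$ and every compact subgroup $G\subset O(n)$, we have
$$
\Delta(G)\,\geq\,\frac{n}{576\,\log\bigl(2n^4\nu(G)\bigr)}.
$$
\end{corollary}

\begin{proof}
Let $m=n^4$, which is at least $3n\log(4n)$ for $n\geq 2$. Define $D>0$ by $D^2\log(2m\,\nu(G))=n$. If $D\geq 1$, the result follows from Theorem \ref{4Main}. Otherwise it follows from the trivial bound $\Delta(G)\geq 1$.
\end{proof}

We now specialize to the groups of Section 3.

\begin{theorem}\label{4Diam}
Let $n\geq 2$.
\begin{itemize}
\item[(1)] We have
$$
\frac{n}{12096\,\log n}\,\leq\,\diam(\ES_n)\,\leq\, n.
$$
\item[(2)] If $1\leq D\leq\sqrt{n/(21\log n)}$, then
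$$
\frac{D^2}{576}\,\leq\,\diam\bigl\{X\in\ES_n\, :\, d(X,\ell^2_n)\leq D\bigr\}\,\leq\, D^2.
$$
\end{itemize}
\end{theorem}

\begin{proof}
Let $G_n$ be given by Proposition \ref{3Group}. All $G_n$-invariant norms have enough symmetries, and $2n^4\nu(G_n)\leq n^{21}$. The lower bound in (1) thus follows from Corollary \ref{4Delta}, since $576\cdot 21=12096$. The lower bound in (2) follows from Theorem \ref{4Main} with $m=n^4$.

Both upper bounds come from the inequality $d(X,Y)\leq d(X,\ell^2_n)\,d(\ell^2_n,Y)$. For (1) we combine it with John's estimate $d(X,\ell^2_n)\leq\sqrt n$.
\end{proof}

\begin{remark}\label{4Rem}\

(1) The distant spaces in Theorem \ref{4Diam} are invariant under one and the same group $G_n$. Since this group has trivial commutant, their John and L\"owner ellipsoids are all multiples of $B$. The formal identity of $\R^n$ realizes the distance between them up to the factor $576$.

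(2) If $n=2^k$, the canonical basis of any $G_n$-invariant norm has basis constant at most $k$. Indeed, let $V_j\in P_k$ be the tensor with $V$ in the $j$th position and $I$ elsewhere. The coordinate projection onto a dyadic block of indices is a product of operators $(I\pm V_j)/2$, so it is contractive. Moreover any initial segment of indices is a disjoint union of at most $k$ dyadic blocks.
\end{remark}

\medskip
\section{Metric entropy of the class of spaces with enough symmetries}

For $\mathcal C\subset\BM_n$ and $t\geq 1$, we let $N(\mathcal C,t)$ be the supremum of the cardinalities of finite subsets of $\mathcal C$ in which any two distinct elements are at distance greater than $t$. It follows from \cite{P2} that for fixed $t>1$, the quantity $\log\log N(\BM_n,t)$ is of order $n$ as $n\to\infty$. The next result shows that on this doubly logarithmic scale, $\ES_n$ is nearly as large as $\BM_n$, even when $t$ grows with $n$.

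\begin{theorem}\label{5Entropy}\
\begin{itemize}
\item[(1)] If $1\leq t\leq n/(20000\log n)$, then
$$
N(\ES_n,t)\,\geq\,\exp\exp\Bigl(\frac{n}{1152\,t}\Bigr).
$$
This remains true for the subclass of all $X\in\ES_n$ such that $d(X,\ell^2_n)\leq 24\sqrt t$.
\item[(2)] If $50\leq t\leq n$, then
$$
N(\ES_n,t)\,\leq\, N(\BM_n,t)\,\leq\,\exp\exp\Bigl(\frac{104\,n\log t}{t}\Bigr).
$$
\end{itemize}
\end{theorem}

For part (2) we need a simple form of Barvinok's approximation theorem \cite{B}. We include its proof in order to have explicit constants.

\begin{lemma}\label{5Approx}
Let $K\subset\R^n$ be a body, let $k\geq 1$ be an integer and set $M=\binom{n+k-1}{k}$. There are points $u_1,\ldots,u_{M^2}\in K$ such that
$$
h_K(y)\leq M^{\frac1{2k}}\max_j\vert\langle u_j,y\rangle\vert,\qquad y\in\R^n.
$$
\end{lemma}

\begin{proof}
The compact set $A=\{\pm u^{\otimes k}\, :\, u\in K\}$ spans the $M$-dimensional space of symmetric $k$-tensors. Equip this space with the Euclidean norm whose unit ball is the ellipsoid of minimal volume containing $A$. By John's theorem \cite{J}, there are at most $M(M+1)/2\leq M^2$ unit vectors $z_j\in A$ and weights $c_j>0$ such that $\sum_jc_j\,z_j\otimes z_j$ is the identity. In particular $\sum_jc_j=M$. For any linear functional $\varphi$, with dual Euclidean norm $\norm{\varphi}$, we deduce that
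$$
\sup_{z\in A}\vert\varphi(z)\vert^2\,\leq\,\norm{\varphi}^2=\sum_jc_j\,\varphi(z_j)^2\,\leq\, M\max_j\vert\varphi(z_j)\vert^2.
$$
Write $z_j=\pm u_j^{\otimes k}$, with repetitions if necessary. It remains to apply the above inequality to the functional which maps $u^{\otimes k}$ to $\langle u,y\rangle^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{5Entropy}]
To prove (1), we set
$$
D=24\sqrt t,\qquad a=\frac{n}{1152\,t}\qquad\hbox{and}\qquad m=\lfloor e^a\rfloor.
$$
The assumption on $t$ gives $a\geq 17\log n$. Hence $m\geq n^{17}\geq 3n\log(4n)$, and also $2\nu(G_n)\leq n^{17}\leq e^a$. It follows that
$$
D^2\log\bigl(2m\,\nu(G_n)\bigr)\leq 576\,t\cdot 2a=n.
$$
Theorem \ref{4Main} now provides $J=\lfloor2^{nm/2}\rfloor$ spaces with enough symmetries, within distance $D$ of $\ell^2_n$, whose mutual distances are greater than $t$. The assumption forces $n\geq 12$, and we have $m\geq e^a/2$. Therefore $J\geq 2^{6m}\geq\exp(e^a)$.

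\smallskip
For (2), let $k=\lceil 50n/t\rceil$. Then $k\leq n$ and $k\leq 51n/t$. Let $M$ be as in Lemma \ref{5Approx} and let $\tau=M^{1/(2k)}$. Since $M\leq(e(n+k)/k)^k$, we have
\begin{equation}\label{5Tau}
9\tau^2\leq\frac{18\,e\,n}{k}\leq t.
\end{equation}
In particular $\tau\leq\sqrt n/3$. Fix a $(2\tau)^{-1}$-net $\Lambda$ of $\sqrt n\,B$ such that
$$
\vert\Lambda\vert\leq\bigl(1+4\tau\sqrt n\bigr)^n\leq e^{n^2}.
$$

Let $X\in\BM_n$. By John's theorem, we may represent $X$ on $\R^n$ with a unit ball $K$ such that $B\subset K\subset\sqrt n\,B$. Choose $u_1,\ldots,u_{M^2}$ as in Lemma \ref{5Approx}, and then $u_j'\in\Lambda$ with $\vert u_j-u_j'\vert\leq(2\tau)^{-1}$. We call $(u_j')_j$ the code of $X$. Set
$$
p(y)=\max_j\vert\langle u_j,y\rangle\vert\qquad\hbox{and}\qquad p'(y)=\max_j\vert\langle u_j',y\rangle\vert.
$$
We have $p\leq h_K\leq\tau p$ and $\vert y\vert\leq h_K(y)$, so that
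$$
\vert p(y)-p'(y)\vert\leq\frac{\vert y\vert}{2\tau}\leq\frac{p(y)}{2}.
$$
Hence $\frac23\,p'\leq h_K\leq2\tau p'$. Suppose that another space $Y$, with unit ball $L$, has the same code. Then $h_K\leq3\tau h_L$ and $h_L\leq3\tau h_K$, and (\ref{5Tau}) shows that $d(X,Y)\leq t$.

Thus $N(\BM_n,t)$ does not exceed the number of codes, which is at most $\exp(n^2M^2)$. By (\ref{5Tau}) we have $M=\tau^{2k}\leq t^k$. Further $\log n\leq(n\log t)/t$, because $(\log s)/s$ decreases for $s\geq e$. We conclude that
$$
\log(n^2M^2)\,\leq\,2\log n+2k\log t\,\leq\,\frac{104\,n\log t}{t}.\qedhere
$$
\end{proof}

\medskip
\section{Examples and applications}

We begin with complex spaces. For these, the distance and the notion of enough symmetries are both defined by means of complex linear maps.

\begin{corollary}\label{6Complex}
For every $n\geq 2$, the class of complex $n$-dimensional spaces with enough symmetries has diameter at least $n/(12096\log n)$.
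\end{corollary}

\begin{proof}
Let $(e_j)$ be the canonical basis of $\C^n$, indexed by the integers modulo $n$. Define $Se_j=e_{j+1}$ and $We_j=e^{2\pi ij/n}e_j$, and consider the Heisenberg group
$$
G=\bigl\{zS^aW^b\, :\, \vert z\vert=1,\ 0\leq a,b<n\bigr\}\subset U(n)\subset O(2n).
$$
A complex matrix commuting with $W$ is diagonal, and a diagonal matrix commuting with $S$ is scalar. Since $G$ contains the unimodular scalars, a $G$-invariant norm on $\R^{2n}=\C^n$ is therefore a complex norm with enough symmetries.

Restricting $z$ to the roots of unity of order dividing $5n$, we obtain a $(2n)^{-1/2}$-net of $G$. Hence $\nu(G)\leq5n^3\leq(2n)^{16}$. Corollary \ref{4Delta}, applied in dimension $2n$, gives
$$
\Delta(G)\,\geq\,\frac{2n}{12096\,\log(2n)}\,\geq\,\frac{n}{12096\,\log n}.
$$
The complex distance between two spaces is at least their real distance, and the result follows.
\end{proof}

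The lower bound in Corollary \ref{4Delta} is useful for many other groups. Here are two cases.

\begin{proposition}\label{6Examples}\
\begin{itemize}
\item[(1)] For every finite subgroup $G\subset O(n)$, we have
$$
\Delta(G)\geq\frac{cn}{\log(n\vert G\vert)}.
$$
\item[(2)] Let $s,k\geq 2$, let $n=s^k$, and let $G$ be the group of all operators $g_1\otimes\cdots\otimes g_k$ on $(\R^s)^{\otimes k}$, with $g_j\in O(s)$. Then $G$ has trivial commutant and
$$
\Delta(G)\geq\frac{c\,n^{1-2/k}}{k\log n}.
$$
\end{itemize}
\end{proposition}

\begin{proof}
Part (1) is immediate from Corollary \ref{4Delta}, since $\nu(G)\leq\vert G\vert$.

In (2), the group $G$ spans $M_n(\R)$ because $O(s)$ spans $M_s(\R)$. By Lemma \ref{2Classical}, (1), the group $O(s)$ has a $(k\sqrt n)^{-1}$-net with at most $(1+2k\sqrt n)^{s^2}\leq n^{4s^2}$ elements. The tensor products of $k$ elements of this net form an $n^{-1/2}$-net of $G$. Hence
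$$
\log\bigl(2n^4\nu(G)\bigr)\leq(5+4ks^2)\log n\leq 6ks^2\log n.
$$
Since $s^2=n^{2/k}$, we conclude by Corollary \ref{4Delta} again.
\end{proof}

For instance, two norms on $\R^n$ which are invariant under the cyclic permutations of the coordinates can be at distance $cn/\log n$. More generally, a finite group can enforce the bound $C\sqrt n$ of the symmetric case only if $\log(n\vert G\vert)$ is at least of order $\sqrt n$. Part (2) shows that this bound also fails, as $s\to\infty$, for orthogonally invariant norms on tensors of any fixed order $k\geq 5$.

The logarithm in (\ref{1Main}) comes from condition (\ref{2Cond}), and it cannot be removed from our argument by choosing a smaller group. Indeed, the net of operators makes us use at least $n$ random vectors. Under a group with trivial commutant, the orbit of each of them spans $\R^n$. The construction thus involves at least $n^2$ vectors, whereas Gluskin's involves only $O(n)$. The following question remains open.

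\smallskip
{\it Is there a constant $c>0$ such that $\diam(\ES_n)\geq cn$ for every $n$?}

\end{document}
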